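\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Nc}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{Compactness in Symplectic Field Theory for arbitrary Hamiltonian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The compactness theorems of Symplectic Field Theory assume a symmetric (stable) structure, closed orbits of Morse--Bott type, and a bound on the $\lambda$-energy. We prove compactness without any of these hypotheses. Bounds on the $\omega$-energy and the topology give subsequences converging, from any base points, to complete holomorphic curves on punctured Riemann surfaces. This covers the splitting of a symplectic manifold along an arbitrary hypersurface. If the $\lambda$-energy is also bounded, the limit is a building with at most countably many levels, and no $\omega$-energy is lost. Examples show that infinitely many levels occur, and that $\omega$-energy can be lost when the $\lambda$-energy is unbounded.
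\end{abstract}

\maketitle

\section{Introduction}

Symplectic Field Theory rests on the compactness theorems of Bourgeois, Eliashberg, Hofer, Wysocki and Zehnder \cite{BEHWZ}; see also Cieliebak and Mohnke \cite{CM}. They concern holomorphic curves in manifolds with cylindrical parts $I\times V$. Here $V$ carries a closed $2$-form $\omega$ of maximal rank, a vector field $R$ spanning its kernel, and a $1$-form $\lambda$ with $\lambda(R)=1$. Curves of fixed topology have a subsequence converging to a holomorphic building, provided that the structure is symmetric ($i_Rd\lambda=0$), the closed orbits of $R$ are of Morse--Bott type, and both the $\omega$-energy and the $\lambda$-energy are bounded. The bound on the $\omega$-energy is usually homological. The other hypotheses restrict the dynamics, and for a general hypersurface none of them is available.

We determine what remains when they are dropped. The main results are stated in Section~\ref{sec:compact}. Theorems~\ref{thm:weak} and~\ref{thm:all} assume only bounds on the $\omega$-energy and the topology. They show that every sequence of base points has a subsequence along which the curves converge to a complete holomorphic curve, defined on a compact nodal Riemann surface with finitely many punctures. At most countably many of these limits are needed, and the remaining ones lie over trajectories of $R$. Theorem~\ref{thm:building} adds the bound on the $\lambda$-energy, but still assumes nothing about the dynamics. The limit is then a building with at most countably many levels, which carries all of the $\omega$-energy. In the Morse--Bott case, symmetric or not, the convergence is that of \cite{BEHWZ} (Theorem~\ref{thm:MB}).

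The closest earlier work is that of Fish and Hofer \cite{FH,FH2}. Using an exponential area bound, they extract a limit, a \emph{feral curve}, from the part of a stretched curve near one end of the neck; Prasad \cite{P1} extended the construction to general hypersurfaces. Fish and Hofer point out that the domain of a feral curve might be conformally a disc, and that a complete compactness theorem is missing. Cristofaro-Gardiner and Prasad \cite{CGP} treat curves of bounded topology whose $\omega$-energy tends to zero, and Prasad \cite{P2} treats the whole neck. In both cases the limits are closed sets, taken in the Hausdorff topology. We obtain holomorphic limits everywhere, and show that the ends of feral curves are always conformal punctures. For degenerate contact forms, Albers, Fuchs and Merry \cite{AFM} extract closed orbits from sequences of bounded energy, and Siefring \cite{Si} shows that a single end can have many limit orbits.

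Our main tool is a differential inequality for $\log|dF|$ whose error terms are controlled by the $\omega$-energy alone. We exploit it by the methods of Brezis--Merle \cite{BM} and Boccardo--Gallou\"et \cite{BG}, much as one studies surfaces of finite total curvature \cite{MSv}. The energy identity comes from Yomdin's quantitative Sard theorem \cite{Y}, which we use to show that the $\omega$-action is single-valued near the closed orbits of bounded period.

Our theorems are sequential, like Theorems 10.4--10.6 of \cite{BEHWZ}; we do not put a metric on the set of limits.

\medskip
\noindent\textbf{Outline of the paper.} Section~\ref{sec:cyl} describes the targets and Section~\ref{sec:curves} contains the estimates. Section~\ref{sec:DM} recalls Deligne--Mumford convergence, and Section~\ref{sec:build} defines the limits. The theorems are proved in Section~\ref{sec:compact}. Section~\ref{sec:ex} gives the examples, and Appendix~\ref{app} studies the action near closed orbits.

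\section{Almost complex manifolds with cylindrical parts}\label{sec:cyl}

\subsection{Cylindrical structures}
Let $V$ be a closed manifold of dimension $2m-1$, with a closed $2$-form $\omega$ and a $1$-form $\lambda$ such that $\lambda\wedge\omega^{m-1}$ vanishes nowhere. Define $R$ by $i_R\omega=0$ and $\lambda(R)=1$. Let $\phi^t$ be its flow, $\xi=\ker\lambda$, and $\pi\colon TV\to\xi$ the projection along $R$. Write $a$ for the first coordinate on $\R\times V$. A \emph{cylindrical} almost complex structure $J$ is translation invariant and satisfies $J\partial_a=R$, $J\xi=\xi$, and $\omega(v,Jv)>0$ for $0\ne v\in\xi$. Nothing is assumed about $d\lambda$.

\subsection{Ends and splitting}
A \emph{target} $(W,J)$ is either $\R\times V$, or the union of a compact \emph{core} $\overline W$ and finitely many \emph{cylindrical parts} attached along its boundary. Each cylindrical part is the product of a component of $V$ with a half-line or a compact interval. The structure $J$ is smooth, is cylindrical on these parts, and is tamed on $\overline W$ by a symplectic form $\omega$ which restricts to the given form on $\partial\overline W$. We fix a $J$-invariant metric, translation invariant on the cylindrical parts, for which $\partial_a,R$ are orthonormal and orthogonal to $\xi$.

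In a sequence of targets $W_n$ only the lengths of the compact intervals vary, and they tend to infinity. This includes the three settings of \cite{BEHWZ}: cylindrical manifolds, manifolds with cylindrical ends, and splitting. Let $\wt W$ be the core with half-cylinders attached. Seen from a sequence of points, a subsequence of $W_n$ converges either to $\wt W$ or, after translation, to $\R\times V$. Convergence of maps is always meant in this sense. Constants $c,C>0$ do not depend on the lengths of the intervals.

\subsection{Dynamics of the vector field $R$}
Let $S^1=\R/\mathbb Z$. Let $\Pc_T$ be the compact set of loops $\gamma\colon S^1\to V$ with $\dot\gamma=T'R(\gamma)$ for some $0<T'\le T$. Fix a positive lower bound $T_0$ for all periods.

Call a compact set in $\R$ \emph{sparse} if, for every $\theta>0$, it can be covered by $O(\delta^{-\theta})$ intervals of length $\delta$ as $\delta\to0$. A sparse set has measure zero, and the length of its $k$th longest gap decays faster than any power of $k$. The following is proved in Appendix~\ref{app}.

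\begin{proposition}\label{prop:action}
There are a $C^1$-open neighborhood $\Uc$ of $\Pc_T$ in the loop space and a continuous function $\Ac\colon\Uc\to\R$ such that $\Ac(\Pc_T)$ is sparse, and the increment of $\Ac$ along any smooth path in $\Uc$ is the integral of $\omega$ over the corresponding cylinder.
\end{proposition}

We say that $R$ is of \emph{Morse--Bott type} if, for every closed orbit, the fixed points of the local return map $P$ form a submanifold with tangent spaces $\ker(dP-\mathrm{id})$. The Morse and Morse--Bott conditions of \cite{BEHWZ} imply this.

\section{Holomorphic curves}\label{sec:curves}

We use the standard local theory \cite{MS}: the similarity principle, the isolation of critical points, removal of singularities, and the fact that $W^{1,4}$ bounds give interior bounds on all derivatives.

\subsection{Energy and area}
Let $F$ be a holomorphic map into a target, and $s+it$ a local coordinate. Put $|dF|=|F_s|$ and $F^*\omega=q_F\,ds\wedge dt$. Over the cylindrical parts write $F=(a,f)$ and $\eta=\pi f_s$, so that
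\begin{equation}\label{eq:CR}
a_s=\lambda(f_t),\qquad a_t=-\lambda(f_s),\qquad \pi f_t=J\eta .
\end{equation}
There $q_F$ is comparable to $|\eta|^2$, and the area form is $da\wedge f^*\lambda+|\eta|^2ds\wedge dt$. Over the core $q_F$ is comparable to $|F_s|^2$. The energies are
\[
E_\omega(F)=\int F^*\omega,\qquad E_\lambda(F)=\sup_\chi\int\chi(a)\,da\wedge f^*\lambda,\qquad E=E_\omega+E_\lambda,
\]
where $\chi\ge0$ has integral $1$ and compact support in a cylindrical part. The form $\omega$ jumps across $\partial\overline W$ by a multiple of $da$, and $da=0$ almost everywhere on $F^{-1}(\partial\overline W)$. So the $\omega$-energy of a compact domain is continuous under $C^1$-convergence. \emph{Intrinsic} distances are those of the metric pulled back by $F$.

\begin{lemma}[Monotonicity]\label{lm:mono}
A relatively compact intrinsic unit ball in a non-constant curve has area at least $c$.
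\end{lemma}

\begin{proof}
Take coordinates at the image of the center in which $J$ and the metric are standard at the origin. Let $\theta$ be the radial primitive of the standard symplectic form. On the intrinsic ball of small radius $r$ and area $A(r)$, we have $|\theta|\le(1+Cr)r/2$ and $F^*d\theta\ge(1-Cr)\,dA$. Stokes' theorem, with a cut-off function of the intrinsic distance, gives $A\le(1+Cr)rA'/2$ almost everywhere. So $e^{Cr}r^{-2}A(r)$ increases for small $r$, and its limit at $0$ is at least $\pi$.
\end{proof}

\begin{lemma}\label{lm:area}
Let $r\ge1$, and let the part of $F$ over a slab $\{0\le a\le r\}$ be compact, with $\omega$-energy $e$. Suppose $0$ is a regular value of $a$, and put $\ell=|\int_{a=0}f^*\lambda|$. Then this part has area at most $C(r\ell+r^2e)$. If $F$ is proper, its part within distance $r$ of the core has area at most $Cr^2E_\omega(F)$.
\end{lemma}

\begin{proof}
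Let $X$ be the integral of $da\wedge f^*\lambda$ over the slab. Since $d\lambda(R,R)=0$, we have $|f^*d\lambda|\le C|\eta||F_s|$. Stokes' theorem for $(1-a/r)f^*\lambda$ gives
\[
X/r\le\ell+C\bigl(e+\sqrt{eX}\bigr),
\]
and the first claim follows. The same holds for $\{-r\le a\le0\}$. If $\{a=0\}$ is a boundary component of the core, extend $\lambda$ from it to a form on the core vanishing near the other components. Stokes' theorem then gives $\ell\le CE_\omega(F)$. If $0$ is a critical value, approximate it by regular values.
\end{proof}

\begin{lemma}\label{lm:ends}
Let $F$ be proper with $E_\omega(F)<\infty$, and let its domain have finite genus and finitely many ends. Then each end is conformally $[0,\infty)\times S^1$, and on it
\[
\liminf_{s\to\infty}\ \frac1s\log\int_{S^1}|F_s|^2\,dt\le0 .
\]
\end{lemma}

\begin{proof}
Restrict $F$ to one end, on which we may assume $a\ge1$ and $a\to+\infty$. Apply Lemma~\ref{lm:area} at a high regular level, above which the $\omega$-energy is small. This shows that $\{a\le r\}$ has area $o(r^2)$. Put $b_L=\min(\log a,L)$. Summing over dyadic ranges of $a$ gives
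\[
D(L):=\int|db_L|^2=o(L).
\]
The function $b_L/L$ is $o(1)$ on the boundary, equals $1$ near infinity, and has Dirichlet integral $o(1)$. So the end has infinite modulus.

Fix $\kappa>0$, and let $L=\kappa\sigma$ with $\sigma\to\infty$. For $s\le\sigma$, the mean of $b_L$ on $\{s\}\times S^1$ is at most $C+\sqrt{\sigma D(L)}=o(\sigma)$. Its oscillation on this circle is at most $1$, except for a set of $s$ of measure at most $D(L)$. So for a set of $s\in[\sigma/2,\sigma]$ of measure at least $1$, the circle lies in $\{a<e^L\}$. That region has area at most $e^{2L}$. Hence $\int|F_s|^2dt\le e^{4\kappa s}$ for one such $s$.
\end{proof}

\subsection{The conformal factor}

\begin{lemma}\label{lm:curv}
Away from the critical points of $F$ there is a smooth $1$-form $\beta$ such that, in every holomorphic chart, $u=\log|F_s|$ satisfies
\begin{equation}\label{eq:curv}
\Delta u\ge\dv\beta-Cq_F,\qquad|\beta|^2\le Cq_F .
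\end{equation}
For a connected curve in $\R\times V$, either $\eta\equiv0$ or the zeros of $\eta$ are isolated.
\end{lemma}

\begin{proof}
On the cylindrical parts take a translation invariant Hermitian connection $\nabla$ which preserves $\xi$ and makes $\partial_a,R$ parallel. Extend it to a Hermitian connection over the core. Since $F_t=JF_s$,
\begin{equation}\label{eq:dbar}
\nabla_sF_s+J\nabla_tF_s=Y,\qquad Y=-J\Tor(F_s,F_t).
\end{equation}
As $\Tor(\partial_a,R)=0$, we have $|Y|\le C|\eta||F_s|$ on the cylindrical parts. The $\xi$-component of \eqref{eq:dbar} and the similarity principle give the last claim. Everywhere we have $|Y|^2\le Cq_F|F_s|^2$.

Put $\nu=F_s/|F_s|$. Write $\nabla_s\nu=\theta_1J\nu+X_1$ and $\nabla_t\nu=\theta_2J\nu+X_2$, with $X_i$ orthogonal to $\nu$ and $J\nu$. Define
\[
\beta=\beta_1ds+\beta_2dt=\langle Y,dF\rangle/|F_s|^2,
\]
which is independent of the chart and satisfies $|\beta|^2\le Cq_F$. Equation \eqref{eq:dbar} splits into
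\[
u_s=\theta_2+\beta_1,\qquad u_t=-\theta_1+\beta_2,\qquad X_1+JX_2=Y^\perp/|F_s| .
\]
Let $\Omega$ be the curvature of $\nabla$. Differentiating $\theta_1=\langle\nabla_s\nu,J\nu\rangle$ and $\theta_2=\langle\nabla_t\nu,J\nu\rangle$ gives
\begin{align*}
\Delta u-\dv\beta=\partial_s\theta_2-\partial_t\theta_1
&=\langle\Omega(F_s,F_t)\nu,J\nu\rangle+2\langle X_2,JX_1\rangle\\
&=\langle\Omega(F_s,F_t)\nu,J\nu\rangle+|X_1|^2+|X_2|^2-|X_1+JX_2|^2 .
\end{align*}
The last term is at least $-Cq_F$. On the cylindrical parts $\Omega$ acts only on $\xi$, and the $\xi$-component of $\nu$ is $\eta/|F_s|$. So the curvature term is $O(|\eta|^2)$ there. Over the core it is $O(|F_s|^2)$. In both cases it is $O(q_F)$.
\end{proof}

The next estimate takes the place of the bound on the $\lambda$-energy.

\begin{proposition}\label{prop:level}
Let $S$ be a closed Riemann surface and $F\colon S\setminus Z\to W$ a non-constant proper curve with $E_\omega(F)<\infty$. Let $M\subset S\setminus Z$ be finite. Let $h$ be a conformal metric on $S\setminus(Z\cup M)$ which is a flat half-cylinder near each removed point, and put $\kappa=\int|K_h|\,dA_h$ and $w=\log|dF|_h$. For $b\in\R$ and $k\ge1$, the truncation $\psi=\min((w-b)^+,k)$ satisfies
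\begin{equation}\label{eq:level}
\int|d\psi|^2\le Ck\,\bigl(E_\omega(F)+\kappa\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:curv}, we have $\dv(\nabla w-\beta)\ge-Cq_F-|K_h|$ with respect to $h$. The function $\psi$ vanishes near $M$ and near the critical points. Cut off the end at each $z\in Z$ along a circle $s=s_z$. Multiply the inequality by $\psi$ and integrate by parts over what remains:
\begin{gather*}
\|d\psi\|_2^2\le k\bigl(CE_\omega(F)+\kappa\bigr)+\|\beta\|_2\|d\psi\|_2+\sum_{z\in Z}B_z(s_z),\\
B_z(s)=\int_{S^1}\psi\,(w_s-\beta_1)\,dt .
\end{gather*}
Since $\|\beta\|_2^2\le CE_\omega(F)$, it suffices to prove $\liminf_{s\to\infty}B_z(s)\le0$.

Suppose instead that $B_z\ge\epsilon>0$ for large $s$. Let $\Psi(w)\le k(w-b)^+$ be the primitive of the truncation. Then
\[
\frac d{ds}\int\Psi(w)\,dt=B_z+\int\psi\beta_1\,dt .
\]
As $\beta\in L^2$, this gives $\int\Psi(w)\,dt\ge\epsilon s-O(\sqrt s)$. By Jensen's inequality, $\int|F_s|^2dt\ge e^{\epsilon s/k}$ for all large $s$. This contradicts Lemma~\ref{lm:ends}.
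\end{proof}

\begin{lemma}\label{lm:reg}
There is $\e_0>0$ with the following property. Let $F_n$ be non-constant curves on an open square $Q$ with $E_\omega(F_n)\le\e_0$. Put $w_n=\log|dF_n|_{h_n}$, where the conformal metrics $h_n$ are uniformly equivalent to the Euclidean one. Suppose that:
\begin{enumerate}
\item[(i)] the truncations of $w_n$ satisfy $\int|d\psi|^2\le M_0k$, with $M_0$ fixed;
\item[(ii)] $w_n\le K$ on a set whose projection to one side of $Q$ has measure bounded below, with $K$ fixed.
\end{enumerate}
Then all derivatives of $F_n$ are bounded on compact subsets of $Q$.
\end{lemma}

\begin{proof}
By (ii), $\psi=\min((w_n-K)^+,k)$ has a zero on each of a family of parallel segments of definite total width. Its $L^2$ norm on their union is therefore at most $C\|d\psi\|_2$. The Poincar\'e--Sobolev inequality gives $\|\psi\|_4^2\le C\|d\psi\|_2^2\le Ck$. So $\{w_n\ge K+k\}$ has measure at most $C/k^2$. Thus, for $u=\log|\partial_sF_n|$, the function $u^+$ is bounded in $L^1(Q)$.

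On a disc $D\Subset Q$, solve $\Delta v_1=\dv\beta$ and $\Delta v_2=-Cq_{F_n}$ with zero boundary values. Both solutions are continuous. By \eqref{eq:curv}, $u-v_1-v_2$ is subharmonic away from the critical points. It tends to $-\infty$ at them, so it is subharmonic on $D$.

Since $\|dv_1\|_2\le\|\beta\|_2\le C$, Trudinger's inequality bounds $\int e^{8|v_1|}$. The inequality of Brezis and Merle \cite[Theorem 1]{BM} gives
\[
\int_D\exp\bigl(2\pi|v_2|/\|\Delta v_2\|_1\bigr)\le2\pi(\operatorname{diam}D)^2 .
\]
This bounds $\int e^{8|v_2|}$ if $\e_0$ is small. On a smaller disc, the mean value inequality now gives $u\le C+v_1+v_2$. Hence $dF_n$ is bounded in $L^4$ there.
\end{proof}

\subsection{Properties of holomorphic cylinders}
For a map defined on a cylinder put $m(s)=\max_t|F_s(s,t)|$.

\begin{lemma}\label{lm:short}
There are $\delta,c_0>0$ such that, if $m\le\delta$ on an interval $I$, then $m(s)\le Ce^{-c_0\operatorname{dist}(s,\partial I)}$ on $I$.
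\end{lemma}

\begin{proof}
By iteration, it suffices to find $\delta$ and $L$ such that $\sup_{[-L,L]}m\le\delta$ implies $m(0)\le\frac12\sup_{[-L,L]}m$. Otherwise take counterexamples with $L\to\infty$ and $\sup m\to0$, and magnify the target by $1/\sup m$. The limit is a non-constant holomorphic map $\R\times S^1\to\C^m$ with bounded derivative. Its derivative is constant by Liouville's theorem, and is zero by periodicity, a contradiction.
\end{proof}

\begin{lemma}\label{lm:zero}
Let $G$ be a non-constant curve on $\C$ or $\R\times S^1$, with bounded gradient and $E_\omega(G)=0$. Then its target is $\R\times V$. In the first case $E_\lambda(G)=\infty$. In the second case $G$ is an orbit cylinder $(a_0+Ts,\phi^{Tt}(x))$ with $|T|\ge T_0$.
\end{lemma}

\begin{proof}
Critical points are isolated, so $G$ avoids the interior of the core, and $\eta=0$. On the universal cover, $G=(\operatorname{Re}H,\phi^{\operatorname{Im}H}(x))$ with $H$ entire and $H'$ bounded. Thus $H$ is affine, and the claims follow.
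\end{proof}

The next lemma is Hofer's bubbling argument \cite{H}, which does not need symmetry.

\begin{lemma}\label{lm:bubble}
For every $E$ there are $\hbar,C_E>0$ such that a curve on the unit disc with $E_\lambda\le E$ and $E_\omega\le\hbar$ satisfies $|dF(0)|\le C_E$. A proper curve of finite topological type with $E(F)\le E$ has at most $CE/T_0$ ends.
\end{lemma}

\begin{proof}
If the first claim fails, rescale the counterexamples by Hofer's lemma, as in \cite[Section 5]{BEHWZ}. The limit is a non-constant plane with bounded gradient, $E_\omega=0$ and $E_\lambda\le E$. This contradicts Lemma~\ref{lm:zero}.

The gradient is therefore bounded on each end of $F$, and all limits of shifts of the end are constants or orbit cylinders. The limit values of $m(s)$ form a connected subset of $\{0\}\cup[T_0,\infty)$. This set is not $\{0\}$, by Lemma~\ref{lm:short} and properness. So all limits are orbit cylinders. For a fixed $\chi$ translated far enough, each end thus contributes at least $T_0/2$ to the integral defining $E_\lambda$.
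\end{proof}

\section{Deligne--Mumford convergence}\label{sec:DM}

Let $\Sigma_n=S_n\setminus(Z_n\cup M_n)$, where the closed connected Riemann surfaces $S_n$ have fixed genus and the finite sets $Z_n,M_n$ have fixed cardinalities. A \emph{neck decomposition} consists of conformal metrics $h_n$ on $\Sigma_n$ and a fixed number of disjoint flat cylinders, the \emph{necks}. A neck is either $[0,N_n]\times S^1$ with $N_n\to\infty$, or $[0,\infty)\times S^1$, and there is one of the second kind around each removed point. The rest of $\Sigma_n$, the \emph{body}, must converge smoothly to a compact surface with boundary.

Attaching half-cylinders to this surface gives finitely many punctured surfaces, the \emph{components}. Precisely, we require embeddings $\varphi_n$ into $\Sigma_n$ of compact sets exhausting the components. They map onto the body, are isometric on the half-cylinders, and $\varphi_n^*h_n$ converges smoothly. The finite necks pair some of the punctures, and so define a nodal surface. We may assume that the twist angles of these necks converge.

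\begin{theorem}[Deligne--Mumford]
A subsequence of $\Sigma_n$ has a neck decomposition.
\end{theorem}

For stable surfaces this is the compactness of the Deligne--Mumford space, written in plumbing coordinates; see \cite{DM}, \cite[Section 4]{BEHWZ} and \cite[Section 2]{HWZ}. For tori, and for spheres with at most two removed points, it is immediate.

We shall refine decompositions in two ways.

\emph{Enlarging the body.} Add to the body a neck segment of fixed length, either at an end of the neck or at a distance tending to infinity from its ends. The second choice creates a component $\R\times S^1$ and splits the neck in two. The metric does not change.

\emph{Blowing up.} Let $x_n$ converge to an interior point of the body, and let $r_n\to0$. Take convergent holomorphic charts $z$ centered at $x_n$. On a fixed small disc replace $h_n$ by $|dz|^2/(2\pi r_n\rho(|z|/r_n))^2$, and interpolate on a fixed annulus around it. Here $\rho$ is smooth, positive, constant near $0$, and $\rho(x)=x$ for $x\ge1$. This creates a neck and a component $\C$.

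In any neck decomposition $\int|K_{h_n}|\,dA$ is bounded. So for proper curves of bounded $\omega$-energy, Proposition~\ref{prop:level} gives
\begin{equation}\label{eq:M}
\int|d\psi|^2\le M_0k
\end{equation}
for all truncations of $w_n=\log|dF_n|_{h_n}$, with $M_0$ independent of $n$.

\section{Holomorphic buildings}\label{sec:build}

Let $F_n\colon S_n\setminus Z_n\to W_n$ be non-constant proper curves of bounded $\omega$-energy, with marked points $M_n$. Write $d_n$ for the intrinsic distance, and fix $\delta$ as in Lemma~\ref{lm:short}.

\subsection{Weak convergence}
Given a neck decomposition, call a component
\begin{itemize}
\item \emph{finite} if $F_n\circ\varphi_n$ converges on it in $C^\infty_{\rm loc}$;
\item \emph{infinite} if $|d(F_n\circ\varphi_n)|\to\infty$ in measure on its compact subsets.
\end{itemize}
Call a neck \emph{short} if $m_n\le\delta$ along it, and \emph{long} if $m_n\ge\delta'$ along it for some $\delta'>0$ independent of $n$. We say that $F_n$ \emph{converges weakly} if, for some neck decomposition, every component is finite or infinite and every neck is short or long.

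Suppose this is so. Necks around marked points cannot be long. Necks around punctures cannot be short, by Lemma~\ref{lm:short} and properness. A component adjacent to a short neck is not infinite, since Lemma~\ref{lm:short} bounds the gradient on its end.

By the same lemma, the part of a short neck at distance at least $L$ from its ends has diameter and area $O(e^{-c_0L})$. So the limit maps extend holomorphically over the adjacent punctures. With synchronized translations, the two values at a node agree. Joining the finite components along the short necks, we obtain finitely many connected nodal holomorphic curves, the \emph{clusters}. Each is defined on a compact nodal surface with finitely many punctures, which correspond to the adjacent long necks. Every marked point lies on a cluster.

\begin{lemma}\label{lm:complete}
A path crossing a segment of length $\ell$ of a long neck has intrinsic length at least $\delta'(\ell-M_0)/3$. In particular, every cluster is intrinsically complete.
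\end{lemma}

\begin{proof}
Use \eqref{eq:M} with $b=\log(\delta'/3)$ and $k=1$. If $|dF_n|\le\delta'/3$ somewhere on a circle $\{s\}\times S^1$, then $\psi$ takes both values $0$ and $1$ on it, so $\int\psi_t^2\,dt\ge1$. The set of such $s$ therefore has measure at most $M_0$. This proves the bound, and the bound passes to the limit.
\end{proof}

We write $(F_n,x_n)\to G$ if $F_n$ converges weakly with $x_n$ as a marked point, and $G$ is the cluster containing that point. Truncate $G$ at depth $L$ in its punctures, and let $K_{L,n}\subset S_n$ be the corresponding region, including its short necks. Each $K_{L,n}$ has bounded $d_n$-diameter. By Lemma~\ref{lm:complete}, each $d_n$-ball of fixed radius about $x_n$ lies in some $K_{L,n}$. So this is Gromov convergence on all intrinsic balls, and
\begin{equation}\label{eq:balls}
E_\omega(G)=\lim_{r\to\infty}\limsup_{n\to\infty}E_\omega\bigl(F_n|_{B(x_n,r)}\bigr).
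\end{equation}
The same holds with $\liminf$, and for the area. By Lemma~\ref{lm:mono}, $G$ is not constant.

\subsection{Broken cylinders}
For a cylinder $F=(a,f)\colon I\times S^1\to\R\times V$, let $e(s)$ be the $\omega$-energy of the part to the left of $s$. The \emph{graph} of $F$ is the set of pairs $(e(s),f(s,\cdot))$ in $\R\times C^\infty(S^1,V)$.

A \emph{broken cylinder} of energy $e\ge0$ is a compact set $\Gamma\subset[0,e]\times C^\infty(S^1,V)$, together with a sparse set $\Lambda\subset[0,e]$ containing $0$ and $e$, such that:
\begin{itemize}
\item[\bf B1] for $x\in\Lambda$, the fiber $\Gamma_x$ is a non-empty connected set of closed orbits;
\item[\bf B2] over each gap $(x_-,x_+)$ of $\Lambda$, the set $\Gamma$ is the graph, shifted by $x_-$, of a finite energy cylinder $\R\times S^1\to\R\times V$ of $\omega$-energy $x_+-x_-$.
\end{itemize}
The limit orbits of the cylinder in B2 lie in $\Gamma_{x_\pm}$. Since $\Lambda$ has measure zero, the $\omega$-energies of these cylinders add up to $e$.

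\subsection{Convergence to a building}
We say that $F_n$ \emph{converges to a building} if it converges weakly, all components are finite with limits of finite energy, and the following holds. From the ends of each long neck one can remove segments on which $F_n$ is uniformly $o(1)$-close to the adjacent limit maps, so that the rest of the neck satisfies:
\begin{itemize}
\item[\bf C1] it lies in a cylindrical part and, with the right orientation, the mean of $a_n(s,\cdot)$ has derivative at least $T_0/2$;
\item[\bf C2] the closures of its graphs converge in the Hausdorff metric to a broken cylinder $\Gamma$, each of whose cylinders is a $C^\infty_{\rm loc}$ limit of shifts of $F_n$;
\item[\bf C3] all limit orbits of an adjacent component, at the relevant puncture, lie in $\Gamma_0$ or $\Gamma_e$ respectively.
\end{itemize}
The \emph{pieces} of the building are the clusters and the cylinders of the broken cylinders. Those in $\wt W$ form the main layer. For any two other pieces in the same cylindrical part, we require the difference of their heights to converge in $[-\infty,\infty]$. They are on the same \emph{level} if the limit is finite. The levels in each cylindrical part form a totally ordered set, which is at most countable. By C1, the cylinders of one broken cylinder lie on different levels, in the order of their gaps.

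\section{Compactness theorems}\label{sec:compact}

\subsection{Statement of the main theorems}
Let $W_n$ be a sequence of targets. Let $F_n$ be non-constant proper holomorphic maps into $W_n$, defined on connected Riemann surfaces of fixed genus, with finitely many ends and a fixed number of marked points.

\begin{theorem}\label{thm:weak}
If $E_\omega(F_n)$ and the number of ends are bounded, a subsequence of $F_n$ converges weakly. In particular, for any points $x_n$, a subsequence of $(F_n,x_n)$ converges to a complete holomorphic curve on a compact nodal surface with finitely many punctures.
\end{theorem}

Call two sequences of points $x_n,x_n'$ \emph{distant} if $d_n(x_n,x_n')\to\infty$.

\begin{theorem}\label{thm:all}
Under the same hypotheses, there are a subsequence and at most countably many mutually distant sequences $x_n^k$ with $(F_n,x_n^k)\to G_k$, such that:
\begin{enumerate}
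\item[(a)] $E_\omega(G_k)>0$ and $\sum_kE_\omega(G_k)\le\liminf E_\omega(F_n)$.
\item[(b)] Every limit of a further subsequence, at points distant from all $x_n^k$, has zero $\omega$-energy. Its components thus lie over trajectories of $R$.
\item[(c)] Only finitely many $G_k$ have target $\wt W$, and these are proper. The preimage under $F_n$ of any compact subset of $\wt W$ stays within bounded intrinsic distance of their base points.
\end{enumerate}
\end{theorem}

When a closed symplectic manifold is split along a hypersurface, the $\omega$-energy of a closed curve depends only on its homology class. So these two theorems apply to closed curves of fixed genus and class, for every co-oriented closed hypersurface.

\begin{theorem}\label{thm:building}
If $E(F_n)$ is bounded, a subsequence of $F_n$ converges to a building, and $E_\omega(F_n)$ converges to the sum of the $\omega$-energies of its pieces.
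\end{theorem}

\begin{theorem}\label{thm:MB}
If moreover $R$ is of Morse--Bott type, then in each broken cylinder $\Lambda$ is finite and every fiber $\Gamma_x$ is a single loop.
\end{theorem}

In that case there are finitely many pieces, and each puncture has one limit orbit. Each $\Gamma$ is a continuous path of loops, so the $V$-components converge uniformly after the necks are reparametrized. After the usual insertion of trivial cylinders and removal of unstable components, this is the conclusion of \cite[Theorems 10.4--10.6]{BEHWZ}, now without symmetry. Theorem~\ref{thm:MB} is proved in Appendix~\ref{app}.

\subsection{Proof of Theorems \ref{thm:weak}, \ref{thm:all} and \ref{thm:building}}
We pass to subsequences without comment. Let $E$ be the bound on the relevant energy. In Theorem~\ref{thm:building} the number of ends is bounded by Lemma~\ref{lm:bubble}. By Lemma~\ref{lm:ends} the domains are punctured surfaces, so we may start from a neck decomposition.

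\subsubsection*{Step 1: Concentration of $\omega$-energy}
Let $\e=\e_0$, or $\e=\min(\e_0,\hbar)$ in the case of Theorem~\ref{thm:building}. We arrange that all $h_n$-balls of some fixed radius have $\omega$-energy at most $\e$.

Let $r_n>0$ be the infimum of the radii of balls with $\omega$-energy greater than $\e$. If $r_n\to0$, choose a ball $B_n=B_{h_n}(x_n,2r_n)$ with $\omega$-energy greater than $\e$. Enlarge the body to contain $x_n$ in its interior, blow up at $x_n$ with scale $r_n$, and repeat.

A blow-up decreases the metric by at most a bounded factor. On $B_{h_n}(x_n,3r_n)$ it multiplies lengths by at least $c/r_n$. So if a ball chosen later met $B_n$, it would have $h_n$-diameter $o(r_n)$. This contradicts the definition of $r_n$. The chosen balls are thus disjoint, and the process stops after at most $E/\e$ rounds. From now on $h_n$, and with it $M_0$, stays fixed.

\subsubsection*{Step 2: Convergence away from the necks}
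Every point of $\Sigma_n$ is the center of a coordinate square of definite size on which the $\omega$-energy is at most $\e_0$ and \eqref{eq:M} holds. If a component is not infinite, then along a subsequence the gradient is bounded on a set of definite measure in one such square. Apply Lemma~\ref{lm:reg} along chains of overlapping squares. All derivatives are then bounded on compact subsets of the component, so it is finite.

Hypothesis (ii) of Lemma~\ref{lm:reg} also holds for arcs of circles. So the same argument gives:
\begin{equation}\label{eq:circle}
\parbox{0.82\textwidth}{if $m_n(s_n)$ is bounded, then all derivatives of $F_n$ are bounded within any fixed $h_n$-distance of $\{s_n\}\times S^1$.}
\end{equation}

\subsubsection*{Step 3: Short and long necks}
If a neck is not long, then $m_n(s_n)\to0$ for some $s_n$. By \eqref{eq:circle} the maps converge around this circle. The limit has a circle of critical points, so it is constant. Let $I_n\ni s_n$ be the maximal interval of the neck on which $m_n\le\delta$. Its length tends to infinity, and each of its endpoints is either an end of the neck or at a distance from $s_n$ tending to infinity.

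Consider an endpoint of the second kind. If it stays near an end of the neck, enlarge the body to absorb it. Otherwise add a unit segment around it to the body. By \eqref{eq:circle} the new component is finite. Its limit $G$ satisfies $m(0)=\delta$, so it is non-constant, and it satisfies $m\le\delta$ on one half of $\R\times S^1$. What remains of $I_n$ is now a short neck. Repeat with the other necks.

To see that this stops, suppose that $N$ components have been created in this step. On the small half of each, choose a circle without critical points of $G$. There is $K$ such that $w_n\ge-K$ on these circles for large $n$. By Lemma~\ref{lm:short}, there is $K'$ such that for each $k\ge1$ and large $n$ we have $w_n\le-K-k$ on the circles a distance $(k+K')/c_0$ further along.

The truncation with $b=-K-k$ therefore falls from $k$ to $0$ across each of $N$ disjoint cylinders of that length. By \eqref{eq:M} and the Cauchy--Schwarz inequality,
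\[
\frac{Nc_0k^2}{k+K'}\le M_0k .
\]
Letting $k\to\infty$ gives $N\le M_0/c_0$. A round which creates no component turns a neck into a short one. So the process stops, with every neck short or long. This proves Theorem~\ref{thm:weak}.

\subsubsection*{Step 4: Exhausting the limits}
Suppose $x_n^1,\dots,x_n^{k-1}$ have been chosen. Let $\sigma_k$ be the supremum of $E_\omega(G)$ over all limits $G$ of further subsequences at points distant from these. If $\sigma_k=0$, or if there are no such points, stop. Otherwise choose $x_n^k$ with $E_\omega(G_k)\ge\sigma_k/2$. Finally pass to a diagonal subsequence. Formula \eqref{eq:balls} gives (a). If the process does not stop, then $\sigma_k\to0$ by (a). This gives (b).

Let $G$ be any limit with target $\wt W$. By Lemma~\ref{lm:area}, its area over each compact set is finite. It is complete, so Lemma~\ref{lm:mono} shows that it is proper.

Moreover $E_\omega(G)\ge c$. To see this, take a non-constant component. If it meets the core, combine Lemmas~\ref{lm:mono} and~\ref{lm:area}. Otherwise $|a|$ attains a minimum on it, and we apply the same lemmas to a slab starting just below this minimum, with $\ell=0$.

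Hence only finitely many $G_k$ have target $\wt W$. Suppose that $F_n(x_n)$ stays in a compact set, but $x_n$ is distant from their base points. Then $x_n$ is distant from all $x_n^k$, and a subsequence has a limit at $x_n$ with positive $\omega$-energy. This contradicts (b). So (c) holds, and Theorem~\ref{thm:all} is proved.

\subsubsection*{Step 5: Long necks of bounded energy}
From now on $E(F_n)\le E$. By Step 1 and Lemma~\ref{lm:bubble}, $|dF_n|_{h_n}\le T$ everywhere for some $T$. So all components are finite, and all limits have finite energy.

Call a circle \emph{bad} if its image meets the core or $|\int f^*\lambda|\le T_0/2$ on it. The cylinders $\R\times S^1\to\wt W$ or $\R\times V$ with $\delta'\le m\le T$ and a bad central circle form a compact family, up to translation. By Lemma~\ref{lm:zero} none of them has zero $\omega$-energy, so their $\omega$-energies have a positive lower bound. Whenever bad circles occur at unbounded distance from the ends of a long neck, add a segment around them to the body. This can happen only finitely often. Then absorb the remaining bad circles by enlarging the body. By \eqref{eq:CR}, the mean of $a_n(s,\cdot)$ has derivative $\int f_n^*\lambda$, so C1 now holds.

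Let $G=(a,g)$ be the limit on a component adjacent to a long neck. By Lemma~\ref{lm:zero}, all limits of shifts of its end are orbit cylinders. Choose $L_n\to\infty$ so slowly that, on the first $L_n$ units of the neck, $F_n$ differs from $G$ by $o(1)$ in every $C^k$ norm and in $\omega$-energy. Then choose $L_n'\to\infty$ so slowly that $L_n-L_n'\to\infty$ and the sets $\{g(s,\cdot):L_n'\le s\le L_n\}$ converge to the full set of limit orbits of $G$. Remove the first $L_n'$ units. Do the same at the other end, if there is one.

Let $(e_n(s),\gamma_n(s))$ be the graph of what remains, and let $e$ be the limit of its $\omega$-energy. The graphs lie in a fixed compact set, so their closures converge to some $\Gamma$. Property C3 holds by the choice of $L_n'$.

By C1, the shifts of $F_n$ by any $s_n$ in the remaining neck subconverge to a cylinder $G$ in $\R\times V$. If $E_\omega(G)=0$, its loops lie in $\Pc_T$. Otherwise $s_n$ moves away from the ends of the remaining neck, and by Lemma~\ref{lm:curv} the energy parameter of $G$ is strictly increasing. So $G$ occupies an open interval in $[0,e]$ of length $E_\omega(G)$. Any $s_n'$ for which $e_n(s_n')$ converges to a point of this interval has $s_n'-s_n$ convergent. Hence $\Gamma$ is exactly the graph of $G$ over the interval.

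Choose such $s_n$ with $e_n(s_n)\to x$ for every rational $x\in[0,e]$, and pass to a diagonal subsequence. Every limit of positive $\omega$-energy is then a shift of one of the resulting cylinders, and their intervals are equal or disjoint. Let $\Lambda$ be the complement of these intervals in $[0,e]$. Then B2 holds, and $\emptyset\ne\Gamma_x\subset\Pc_T$ for $x\in\Lambda$.

For each $j$, the part of the $n$th graph with $|e_n-x|\le1/j$ is connected. The Hausdorff limits of these parts, along a diagonal subsequence, are nested connected compact sets with intersection $\{x\}\times\Gamma_x$. So $\Gamma_x$ is connected, and B1 holds.

\subsubsection*{Step 6: The energy identity and the levels}
It remains to show that $\Lambda$ is sparse. Take $\Uc$ and $\Ac$ from Proposition~\ref{prop:action}. The set of $x$ with $\Gamma_x\not\subset\Uc$ is compact and disjoint from $\Lambda$. Cover $\Lambda$ by finitely many open intervals $I$ whose closures avoid this set.

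For large $n$ we have $\gamma_n(s)\in\Uc$ whenever $e_n(s)\in I$. These $s$ form an interval, on which $e_n(s)-\Ac(\gamma_n(s))$ is constant. So $x-\Ac(\gamma)$ is constant on the part of $\Gamma$ over $I$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda\ \text{lies in finitely many translates of}\ \Ac(\Pc_T).
\end{equation}
Thus $\Lambda$ is sparse, and C2 holds.

The $\omega$-energy of the body, the short necks and the removed segments converges to that of the clusters. The $\omega$-energy of each remaining neck converges to $e$, which is the sum over its cylinders. A last diagonal argument makes all differences of heights converge. This proves Theorem~\ref{thm:building}.\qed

\section{Sharpness}\label{sec:ex}

The examples are cylinders over gradient lines, as in Floer theory and in \cite{Si}. All are symmetric.

\begin{proposition}
For suitable cylindrical structures on $\R\times T^3$, each of the following occurs.
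\begin{enumerate}
\item[(a)] The graphs of cylinders of bounded energy converge to a broken cylinder whose set $\Lambda$ is any prescribed sparse set with minimum $0$, for instance a Cantor set.
\item[(b)] Such graphs converge to a broken cylinder with $\Lambda=\{0\}$, where $\Gamma_0$ is an arc of distinct orbits.
\item[(c)] Cylinders $F_n$ satisfy $E_\omega(F_n)\to1$, but every limit of $(F_n,x_n)$ has zero $\omega$-energy.
\end{enumerate}
\end{proposition}

\begin{proof}
On $S^1\times T^2$ take $\lambda=d\theta$, $\omega=dx\wedge dy+dH\wedge d\theta$ and $J\partial_x=\partial_y$, where $H=H(x,y)$. Then $R=\partial_\theta-J\nabla H$. If $\dot z=\nabla H(z)$ and $d\ge1$ is an integer, the cylinder
\[
F(s,t)=\bigl(d\cdot s,\ d\cdot t,\ z(d\cdot s)\bigr)
\]
is holomorphic. Its $\lambda$-energy is $d$, and its $\omega$-energy is $d$ times the increment of $H$ along $z$.

Take $H=H_0(x)+b(y)H_1(x)$ as follows. The function $b$ is flat at $0$ and has critical points $y_n\to0$ with $b(y_n)>0$. On an arc $[0,D]$ we have $H_0'\ge0$, and $H_1'>0$ in the interior. Both derivatives vanish at $0$ and $D$, and $H_1(D)-H_1(0)=1$. Then $(0,D)\times\{y_n\}$ is a gradient line $z_n$ between two critical points.

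For (a), suppose $\Lambda\ne\{0\}$, and let $\ell_1\ge\ell_2\ge\cdots$ be the lengths of its gaps. Place disjoint intervals $(\alpha_k,\alpha_k+k^{-2})$ in the same order as the gaps, filling $[0,D]$ up to a null set. On $[0,D]$ put $H_0(0)=0$ and
\[
H_0'(x)=\sum_k\ell_kk^2\chi\bigl(k^2(x-\alpha_k)\bigr),
\]
where $\chi$ is smooth, positive on $(0,1)$, zero elsewhere, and has integral $1$. The series converges smoothly because $\ell_k$ decays faster than any power. The critical values of $H_0$ on $[0,D]$ form $\Lambda$. With $d=1$, the graphs converge to the broken cylinder over $[0,D]\times\{0\}$.

For (b), which also covers $\Lambda=\{0\}$ in (a), take $H_0=0$ and $d=1$. For (c), take $H_0=0$ and $d=\lceil1/b(y_n)\rceil$. Then $E_\omega(F_n)\to1$, while $|\eta|\le Cb(y_n)|F_s|$ everywhere. So $\eta=0$ on every limit.
\end{proof}

By (a) and (b), the conclusion of \cite{BEHWZ} is false without non-degeneracy, and sparseness is exactly the right condition on $\Lambda$. By (c), the inequality in Theorem~\ref{thm:all}(a) can be strict. We do not know whether it can be strict for closed curves in a splitting along a non-symmetric hypersurface.

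\appendix
\section{The action near closed orbits}\label{app}

\subsection{Local actions}
Fix $r$ below the convexity radius of $V$, and let $\gamma_0\in\Pc_T$. For a Lipschitz loop $\gamma$ pointwise within $r$ of $\gamma_0$, let $\Ac_{\gamma_0}(\gamma)$ be the integral of $\omega$ over the geodesic homotopy from $\gamma_0$ to $\gamma$. By Stokes' theorem, the increments of $\Ac_{\gamma_0}$ along homotopies in this set are integrals of $\omega$. The intersection of two such sets is path-connected, so two local actions differ on it by a constant.

Let $D$ be a small closed transversal disc at $y_0=\gamma_0(0)$. Let $P(y)=\phi^{\tau(y)}(y)$ be the return map, where $\tau(y_0)$ is the period of $\gamma_0$. Let $c_y$ be the loop which follows the trajectory from $y$ to $P(y)$ and then, in a short fixed time, the segment from $P(y)$ back to $y$. The function $\Gc(y)=\Ac_{\gamma_0}(c_y)$ is smooth. Since $i_R\omega=0$, only the segment contributes to its derivative, so
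\[
|d\Gc(y)|\le C|P(y)-y| .
\]
Every orbit in $\Pc_T$ near $\gamma_0$ is a reparametrization of $c_y$ for a fixed point $y$. Its local action is therefore a critical value of $\Gc$.

Yomdin's theorem \cite{Y} says that the critical values of a $C^k$ function on a closed $d$-dimensional ball can be covered by $O(\delta^{-d/k})$ intervals of length $\delta$. So the local actions of the orbits near $\gamma_0$ lie in a sparse set.

\subsection{Proof of Proposition \ref{prop:action}}
Choose finitely many closed $C^0$-balls $U_i$, with local actions $\Ac_i$, whose interiors cover $\Pc_T$ and for which $K_i=\Ac_i(\Pc_T\cap U_i)$ is sparse. Let $\Nc$ be the graph with vertices $i$ and an edge $ij$ whenever $i\ne j$ and $\Pc_T\cap U_i\cap U_j\ne\emptyset$. The constants $c_{ij}=\Ac_i-\Ac_j$ form a $1$-cochain $c$ on $\Nc$. It need not be exact, and its periods may be dense in $\R$.

For $\delta>0$ define a finer graph $\Nc_\delta$. Its vertices are the pairs $(i,I)$, where $I$ is a component of the open $\delta$-neighborhood of $K_i$. Join $(i,I)$ to $(j,I')$, for $i\ne j$, if some $\gamma\in\Pc_T\cap U_i\cap U_j$ has $\Ac_i(\gamma)\in I$ and $\Ac_j(\gamma)\in I'$. Let $\nu$ be the total number of intervals of length $\delta$ needed to cover the $K_i$. Then there are at most $\nu$ vertices, and their intervals have total length at most $3\delta\nu$.

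For $\delta'<\delta$ the projection $\Nc_{\delta'}\to\Nc$ factors through $\Nc_\delta$. So the image of $H_1(\Nc_\delta;\mathbb Q)$ in $H_1(\Nc;\mathbb Q)$ decreases with $\delta$. For small $\delta$ it is a fixed subspace $H$, of dimension $d$ say. We claim that $c$ vanishes on $H$.

The space $H$ has a basis consisting of images $z$ of simple cycles of $\Nc_\delta$. Each $z$ is an integer chain with coefficients at most $\nu$ in absolute value. Let the cycle have vertices $(i_k,I_k)$, and edges given by orbits $\gamma_k$. Regrouping the sum gives
\[
|c(z)|=\Bigl|\sum_k\bigl(\Ac_{i_k}(\gamma_k)-\Ac_{i_k}(\gamma_{k-1})\bigr)\Bigr|\le\sum_k|I_k|\le3\delta\nu .
\]
The matrix of this basis has a non-zero integer minor of size $d$. By Cramer's rule, a fixed $v\in H$ has coefficients $O(\nu^{d-1})$ in the basis. Hence $|c(v)|=O(\delta\nu^d)$. This tends to $0$ with $\delta$, because the $K_i$ are sparse. The claim follows.

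Fix a small $\delta$. The pull-back of $c$ to $\Nc_\delta$ is exact, so there are constants $b(i,I)$ with $\Ac_i+b(i,I)=\Ac_j+b(j,I')$ along every edge. Put
\[
\Ac(\gamma)=\Ac_i(\gamma)+b(i,I)\qquad\text{if }\gamma\in U_i\text{ and }\Ac_i(\gamma)\in I .
\]
These definitions agree on a $C^1$-neighborhood of $\Pc_T$. Indeed, if loops in $U_i\cap U_j$ converge to $\gamma\in\Pc_T$, then $\gamma\in U_i\cap U_j$, and $\gamma$ provides the required edge. On a smaller neighborhood $\Uc$, the function $\Ac$ is locally a local action plus a constant. Finally, $\Ac(\Pc_T)$ lies in finitely many translates of the $K_i$.\qed

\subsection{Proof of Theorem \ref{thm:MB}}
We use the length argument of {\L}ojasiewicz and Simon \cite{Sim}. Near $y_0$ the fixed points of $P$ form a connected manifold on which $d\Gc=0$, and $P-\mathrm{id}$ is non-degenerate in the normal directions. So
\[
|\Gc(y)-\Gc(y_0)|\le C|P(y)-y|^2 .
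\]
In particular $\Ac(\Pc_T)$ is finite, and so is $\Lambda$ by \eqref{eq:Lambda}.

Use the coordinates $(y,\vartheta)\mapsto\phi^\vartheta(y)$, in which $\omega$ is pulled back from $D$. A loop $\gamma$ which is $C^1$-close to $\gamma_0$ lifts to a path $(y(t),\vartheta(t))$ with $|\dot y|\le C|\pi\dot\gamma|$. Choose $t_0$ near $0$ with $\vartheta(t_0)=0$, and put $y_1=y(t_0+1)$. Then $P(y_1)=y(t_0)$, so $|P(y_1)-y_1|\le C\|\pi\dot\gamma\|_2$. The difference $\Ac_{\gamma_0}(\gamma)-\Gc(y_1)$ is the area enclosed in $D$ by the path $y(t)$ and the segment between its endpoints. That area is $O(\|\pi\dot\gamma\|_2^2)$. Therefore
\[
|\Ac_{\gamma_0}(\gamma)|\le C\|\pi\dot\gamma\|_2^2 .
\]

Consider a segment of a neck whose loops stay near $\gamma_0$, and put $\alpha(s)=\Ac_{\gamma_0}(\gamma_n(s))$. Then $\alpha'\ge c\|\eta\|_2^2\ge c'|\alpha|$. So $\|\eta\|_2\le C\alpha'|\alpha|^{-1/2}$ where $\alpha\ne0$, and
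\[
\int\|\eta\|_2\,ds\le C\max|\alpha|^{1/2}.
\]
Let $\bar y(s)$ and $\bar\vartheta(s)$ be the means over $t\in[0,1]$ of the coordinates of $\gamma_n(s)$. Both $dy$ and $d\vartheta-\lambda$ vanish on $R$, and $\int\lambda(f_s)\,dt=0$ by \eqref{eq:CR}. Hence $|\bar y'|+|\bar\vartheta'|\le C\|\eta\|_2$.

Suppose that a fiber $\Gamma_x$, with $x\in\Lambda$, contains $\gamma_0$ and another loop. Follow the neck from an approximation of $\gamma_0$ towards an approximation of the other loop. Stop when the $C^1$-distance from $\gamma_0$ first reaches a small fixed value. The final loops converge to an orbit $\gamma_1\ne\gamma_0$ in $\Gamma_x$. On these segments $\max|\alpha|\to0$, so $\gamma_0$ and $\gamma_1$ have the same $\bar y$ and $\bar\vartheta$. But a closed orbit near $\gamma_0$ lifts to $(\bar y,\bar\vartheta+\tau(\bar y)(t-\frac12))$, and is determined by these two means. This is a contradiction.\qed

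\end{document}
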